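\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CR}{\mathcal{R}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
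\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\GL}{GL}

\title{Toric degenerations and zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every dimension $n\geq 2$ there are smooth complex projective varieties which have no toric degeneration in any projective embedding. None of their Newton--Okounkov semigroups is finitely generated and none of their tropicalizations has a maximal prime cone, which answers a question of Kaveh and Manon in the negative.

For hypersurfaces the result is sharp: a very general hypersurface of degree $d$ in $\BP^{n+1}$ has a toric degeneration if and only if $d\leq 2n+1$, and for larger $d$ the least number of rational varieties into which it can be broken is $d-2n$. The obstruction lies in the Chow group of zero-cycles.
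\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety of dimension $n$ over $\CC$. By a \emph{degeneration} of $X$ we mean a flat projective morphism $\CX\to B$ to a smooth connected pointed curve $(B,0)$ such that $\CX_b\cong X$ for all $b\neq 0$. It is a \emph{toric degeneration} if the special fiber $\CX_0$ is a toric variety, which is required to be reduced and irreducible but need not be normal. Toric degenerations exist for example for Schubert varieties \cite{Cal02} and spherical varieties \cite{AB04}, and they are used to construct integrable systems on $X$ \cite{HK15}.

There is a general method for producing them. An ample line bundle $L$ and a surjective valuation $\nu\colon\CC(X)^*\to\BZ^n$ determine the Newton--Okounkov semigroup
\begin{equation}\label{semigroup}
\Gamma(L,\nu)=\{(m,\nu(s/s_0^m))\ |\ m\geq 0,\ 0\neq s\in H^0(X,L^m)\}\subset\BN\times\BZ^n,
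\end{equation}
where $s_0$ is a fixed rational section of $L$. If $\Gamma(L,\nu)$ is finitely generated, in other words if the section ring of $L$ has a finite Khovanskii basis, then $X$ has a toric degeneration by a theorem of Anderson \cite{And13}. Kaveh and Manon related such valuations to prime cones of tropical varieties, and asked whether every projective variety has an embedding whose tropicalization contains a prime cone of maximal dimension \cite[Problem 1]{KM19}. This would give every projective variety a toric degeneration.

For a fixed $L$ there are obstructions already on curves. If $X$ is a smooth curve, then $\Gamma(L,\ord_p)$ is finitely generated only when $L(-(\deg L)p)$ is torsion, see \cite{LM09,And13}, and Ilten and Wrobel \cite{IW20} found singular rational plane curves for which no valuation works. On a smooth curve, however, the difficulty disappears on replacing $L$ by $\CO(p)$. In arbitrary dimension there are two positive results which come close to a toric degeneration. One can always choose $\nu$ such that the Newton--Okounkov body is a rational simplex \cite{AKL14}, and every $X$ degenerates to a variety with an effective action of a torus of dimension $n-1$ \cite{KMM23}. As far as we know, there was no example of a variety for which every embedding fails.

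Our main result shows that sufficiently ample hypersurfaces in any ambient variety are such examples.

\begin{theorem}[\ref{main}]\label{inmain}
Let $Y$ be a smooth projective variety of dimension $n+1\geq 3$, let $A$ be a very ample divisor on $Y$ and let $X\in|dA|$ be very general, where $d\geq 2n+2$. Then $X$ has no toric degeneration.

More precisely, if the special fiber of a degeneration of $X$ is generically reduced and all its irreducible components are rationally connected, then it has at least $d-2n$ components.
\end{theorem}

No polarization is fixed here, and the degeneration is not assumed to be $\CC^*$-equivariant. It does matter that the general fiber is $X$ itself. If $X$ is also allowed to move in its moduli space, then of course every hypersurface in $\BP^{n+1}$ can be deformed to a binomial one.

For $Y=\BP^{n+1}$ both bounds in Theorem \ref{inmain} are optimal.

\begin{theorem}[\ref{sharp}]\label{insharp}
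Let $X\subset\BP^{n+1}$ be a very general hypersurface of degree $d$, with $n\geq 2$. Then $X$ has a toric degeneration if and only if $d\leq 2n+1$. Among the degenerations of $X$ whose special fiber is a reduced union of rational varieties, the least number of components is $\max(1,d-2n)$.
\end{theorem}

The closest earlier result is due to Ilten and Lautsch \cite{IL23}. They proved that a general hypersurface has a toric Gr\"obner degeneration inside $\BP^{n+1}$, after a linear change of coordinates, exactly when $d\leq 2n+1$. In particular the existence of toric degenerations in this range is theirs. Theorem \ref{insharp} shows that neither re-embedding $X$ nor using more general families enlarges the range.

Theorem \ref{inmain} answers the question of Kaveh and Manon.

\begin{corollary}[\ref{khov}]
Let $X$ be as in Theorem \ref{inmain}. Then $\Gamma(L,\nu)$ is not finitely generated for any ample $L$ and any $\nu$, and no projective embedding of $X$ has a tropicalization with a prime cone of maximal dimension.
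\end{corollary}

Thus the results of \cite{AKL14} and \cite{KMM23} cannot be improved to finite generation, or to a torus of dimension $n$. The same method shows that the blow-up of $X$ at a point is never a Mori dream space, however special the point is, see Corollary \ref{dream}.

The proof has two steps. The first extends the torsion condition for curves to all dimensions and all degenerations.

\begin{theorem}[\ref{obstruction}]
If a smooth projective variety $X$ of dimension $n$ has a toric degeneration, then there are an ample line bundle $L$ and a point $p\in X$ such that $c_1(L)^n$ is a multiple of $[p]$ in $\CH_0(X)$.
\end{theorem}

To see this we specialize one complete intersection zero-cycle in two different models of the same generic fiber, the given one and the trivial one. The second step, Theorem \ref{support}, says that on a very general hypersurface of degree $d$ in $\BP^{n+1}$ a nonzero cycle whose class is proportional to $c_1(\CO(1))^n$ involves at least $d-2n$ points. Here we follow the method of Voisin \cite{Voi94,Voi96}, which combines Mumford's argument \cite{Mum68} with the positivity properties of the universal hypersurface going back to Clemens and Ein \cite{Cle86,Ein88}. Voisin, and later Chen, Lewis and Sheng \cite{CLS21}, used it to show that distinct points on very general hypersurfaces of large degree are not rationally equivalent. For plane curves the bound $d-2$ appears in the work of Xu \cite{Xu96}.

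Section \ref{back} collects the standard facts on degenerations and zero-cycles that we need. We construct the obstruction in Section \ref{centers} and show in Section \ref{cycles} that it does not vanish, which proves Theorem \ref{inmain}. Section \ref{relation} contains the applications to Khovanskii bases and Mori dream spaces and two open questions. In Section \ref{examples} we construct the degenerations needed for Theorem \ref{insharp} and look more closely at surfaces and products.

\section{Background}\label{back}

Varieties are integral and defined over $\CC$. A property holds for a \emph{very general} point of a variety if it holds outside a countable union of proper closed subsets. A projective variety is called \emph{rationally connected} if a resolution of it is. A toric variety contains a dense torus orbit, so it is rational and in particular rationally connected.

\subsection{Degenerations}
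A degeneration $\pi\colon\CX\to B$ of $X$ is \emph{trivialized} if we are given an isomorphism $\pi^{-1}(B^*)\cong X\times B^*$ over $B^*=B\setminus\{0\}$.

\begin{lemma}\label{triv}
For every degeneration of $X$ there is a trivialized degeneration of $X$ with the same special fiber.
\end{lemma}
\begin{proof}
The scheme of isomorphisms from $X\times B^*$ to $\pi^{-1}(B^*)$ over $B^*$ is open in a relative Hilbert scheme, so it is a countable union of schemes of finite type. It maps onto the uncountable set $B^*(\CC)$. Hence it contains an irreducible curve which dominates $B$. Let $B'$ be the normalization of $B$ in the function field of this curve and let $0'\in B'$ lie over $0$. The pullback of $\CX$ to a small enough neighborhood of $0'$ is trivialized, and its fiber over $0'$ is $\CX_0$.
\end{proof}

We will also use Gr\"obner degenerations. Let $I\subset\CC[z_1,\dots,z_a]$ be a prime ideal which is homogeneous for some positive degrees of the $z_i$, and let $X=\Proj\CC[z]/I$. For $w\in\BZ^a$ we write $\ini_w(I)$ for the ideal generated by the parts of lowest $w$-weight of the elements of $I$. It has the same Hilbert function as $I$, and $\Proj\CC[z]/\ini_w(I)$ is the special fiber of a degeneration of $X$ over $\BA^1$ \cite[Section 15.8]{Eis95}.

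\subsection{Zero-cycles in families}
We write $\CH_0(X)$ for the group of zero-cycles modulo rational equivalence and $\CH_0(X)_\BQ=\CH_0(X)\otimes\BQ$. The following is \cite[Lemma 3.2]{Voi14}, applied to all multiples of a cycle.

\begin{lemma}\label{countable}
Let $\CY\to T$ be a smooth projective morphism of relative dimension $n$ to a smooth variety and let $z\in\CH^n(\CY)$. The set of $t\in T$ with $z_t=0$ in $\CH_0(\CY_t)_\BQ$ is a countable union of closed subvarieties of $T$.
\end{lemma}

The next lemma is the relative version of Mumford's theorem on holomorphic forms and rational equivalence \cite{Mum68,Voi94}. We include a proof of the case we need.

\begin{lemma}\label{mumford}
Let $\CY\to S$ be a smooth projective morphism to a smooth variety of dimension $r$. Let $\tau_1,\dots,\tau_l$ be sections and $a_1,\dots,a_l$ integers such that $\sum_j a_j[\tau_j(s)]=0$ in $\CH_0(\CY_s)_\BQ$ for all $s\in S$. Then
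\[ \sum_j a_j\,\tau_j^*\eta=0\qquad\text{for all }\eta\in H^0(\CY,\Omega^r_{\CY}).\]
\end{lemma}
\begin{proof}
Let $K$ be an algebraic closure of $\CC(S)$. We first note that the relation holds in $\CH_0(\CY_K)_\BQ$. Indeed, all the data are defined over a countable algebraically closed subfield $k_0\subset\CC$. Write $S_0$ for the model of $S$ over $k_0$ and choose $s\in S(\CC)$ lying over the generic point of $S_0$. Then $K$ and $\CC$ are algebraically closed extensions of $k_0(S_0)$ of the same transcendence degree. An isomorphism between them over $k_0(S_0)$ identifies the scheme $\CY_K$ with $\CY_s$, compatibly with the sections.

A point $y\in\CY_K(K)$ is a morphism $\Spec K\to\CY$, so it defines an element $y^*\eta$ of the one-dimensional $K$-vector space $\Omega^r_{K/\CC}$. Since $H^0(S,\Omega^r_S)$ injects into this space, it suffices to show that the additive extension of $y\mapsto y^*\eta$ vanishes on the divisor of a rational function $g$ on a smooth projective $K$-curve $D$ mapping to $\CY_K$.

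Let $s_1,\dots,s_r$ be a transcendence basis of $K$ over $\CC$ and put $\theta=ds_1\wedge\dots\wedge ds_r$. We have $\Omega^{r+1}_{D/\CC}\cong\Omega^1_{D/K}\otimes_K K\theta$, so that
\[ \frac{dg}{g}\wedge\eta=\beta\otimes\theta \]
for a rational $1$-form $\beta$ on $D$ over $K$. Let $z$ be a local parameter at $y\in D(K)$. Near $y$ the sheaf $\Omega^1_{D/\CC}$ is free on $dz,ds_1,\dots,ds_r$, and we can write $\eta=f\theta+dz\wedge\eta'$ with $f$ and $\eta'$ regular. Since $y^*z=0$ we have $y^*\eta=f(y)\theta$. On the other hand $dg/g-\ord_y(g)\,dz/z$ is regular at $y$, and hence $\Res_y\beta=\ord_y(g)f(y)$. The residue theorem on $D$ now gives $\sum_y\ord_y(g)\,y^*\eta=0$.
\end{proof}

\subsection{Line bundles on hypersurfaces}

\begin{lemma}\label{pic}
Let $Y$ be a smooth projective variety of dimension $n+1\geq 3$, let $A$ be very ample and let $X\in|dA|$ be very general, with $d\geq 4$. Then every line bundle on $X$ has a positive power which extends to $Y$.
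\end{lemma}
\begin{proof}
For $n\geq 3$ we have $\Pic(Y)\cong\Pic(X)$ by the Lefschetz theorem. For $n=2$ the Lefschetz theorem gives $\Pic^0(Y)\cong\Pic^0(X)$. The Noether--Lefschetz theorem in its general form \cite{Moi67}, \cite[Section 3.3]{Voi03} says that, if $h^{2,0}(X)>h^{2,0}(Y)$, then all rational Hodge classes in $H^2(X)$ of a very general $X$ come from Hodge classes on $Y$. It remains to check this inequality. Kodaira vanishing gives an exact sequence
\[ H^0(Y,K_Y+dA)\to H^0(X,K_X)\to H^1(Y,K_Y)\to 0,\]
and $h^1(Y,K_Y)=h^{2,0}(Y)$. The first map is nonzero, because for $d\geq 4$ the divisor $K_Y+dA$ is globally generated by Kodaira vanishing and Castelnuovo--Mumford regularity.
\end{proof}

\section{Centers of a degeneration}\label{centers}

In this section $X$ is a smooth projective variety of dimension $n\geq 1$, and $\pi\colon\CX\to B$ is a trivialized degeneration of $X$ whose special fiber is generically reduced. By flatness $\CX$ is integral, and the irreducible components $V_1,\dots,V_k$ of $\CX_0$ have dimension $n$.

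The trivialization defines a rational map $\varphi\colon\CX\dashrightarrow X$. The morphism $\pi$ is smooth at the generic point of each $V_i$, so the local ring of $\CX$ there is a discrete valuation ring and $\varphi$ is defined there. We call the closure $Z_i\subset X$ of $\varphi(V_i)$ the \emph{center} of $V_i$.

\begin{proposition}\label{specialize}
There is an ample line bundle $L$ on $X$ such that
\[ c_1(L)^n=z_1+\dots+z_k\in\CH_0(X),\]
where $z_i$ is a nonzero effective zero-cycle supported on $Z_i$.
\end{proposition}
\begin{proof}
After shrinking $B$ we may assume that $\CX$ is a closed subscheme of $\BP^M\times B$. Let $W\subset\CX_0$ be the dense open set of points at which $\pi$ is smooth and $\varphi$ is defined. A general linear subspace $\Lambda\subset\BP^M$ of codimension $n$ misses $\CX_0\setminus W$ and meets each $V_i$ transversally in $\deg V_i$ points. The scheme
\[ C=\CX\cap(\Lambda\times B)\]
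is proper over $B$ and \'etale over $B$ along its fiber $C_0$. Shrinking $B$ again, we may assume that $C\to B$ is finite \'etale. The map $\varphi$ is defined at every point of $C$, so we get a finite morphism
\[ \psi=(\varphi,\pi)\colon C\to X\times B.\]

Since $X\times B$ is smooth, the restriction of $\CO_{\BP^M}(1)$ to $\pi^{-1}(B^*)\cong X\times B^*$ extends to a line bundle $\CL$ on $X\times B$. Let $\iota\colon X\to X\times B$ be the inclusion of the fiber over $0$ and put $L=\iota^*\CL$. This bundle is numerically equivalent to the very ample bundles $\CL_b$ for $b\neq 0$, so it is ample.

Over $B^*$ the morphism $\psi$ identifies $C$ with the complete intersection of $n$ sections of $\CL$. By the localization sequence \cite[Proposition 1.8]{Ful98} there is a class $\gamma\in\CH_1(X)$ with
\[ c_1(\CL)^n=\psi_*[C]+\iota_*\gamma\in\CH_1(X\times B).\]
We intersect this equality with the Cartier divisor $X\times\{0\}$. Its normal bundle is trivial, so $\iota^*\iota_*\gamma=0$ \cite[Proposition 2.6]{Ful98}. By the projection formula \cite[Proposition 2.3]{Ful98} we have $\iota^*\psi_*[C]=\varphi_*[C_0]$. Therefore
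\[ c_1(L)^n=\sum_{i=1}^k\ \sum_{x\in V_i\cap\Lambda}[\varphi(x)],\]
and we take for $z_i$ the inner sum.
\end{proof}

\begin{theorem}\label{obstruction}
Let $X$ be a smooth projective variety of dimension $n\geq 1$. Suppose that $X$ has a degeneration whose special fiber is generically reduced and has $k$ irreducible components, all rationally connected. Then there are an ample line bundle $L$, points $p_1,\dots,p_k\in X$ and positive integers $m_1,\dots,m_k$ such that
\[ c_1(L)^n=m_1[p_1]+\dots+m_k[p_k]\in\CH_0(X).\]
In particular this holds with $k=1$ if $X$ has a toric degeneration.
\end{theorem}
\begin{proof}
By Lemma \ref{triv} we may assume that the degeneration is trivialized. Choose a resolution $\widetilde V_i\to V_i$ on which $\varphi$ induces a morphism $\widetilde V_i\to Z_i$. This morphism is surjective, and any two points of $\widetilde V_i$ are joined by a chain of rational curves. Hence all points of $Z_i$ have the same class $[p_i]$ in $\CH_0(X)$, and we conclude by Proposition \ref{specialize}.
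\end{proof}

\begin{remark}
Generic reducedness cannot be dropped: every hypersurface of degree $d$ in $\BP^{n+1}$ degenerates to a hyperplane of multiplicity $d$.
\end{remark}

\section{Zero-cycles on very general hypersurfaces}\label{cycles}

\subsection{Forms on the universal hypersurface}
Fix $n\geq 1$ and $d\geq 2n+2$. We write $\BP=\BP^{n+1}$ and $P_e=H^0(\BP,\CO(e))$. Let $U\subset P_d$ be the open set of polynomials $F$ defining a smooth hypersurface $X_F$, and let $r=\dim U$. The universal hypersurface
\[ \CU=\{(F,p)\in U\times\BP\ |\ F(p)=0\}\]
is smooth of dimension $r+n$. The projection $\rho\colon\CU\to\BP$ is smooth as well, and
\begin{equation}\label{vertical}
\ker d\rho_{(F,p)}=\{H\in P_d\ |\ H(p)=0\}.
\end{equation}

For $H\in P_d$ let $\partial_H$ be the corresponding constant vector field on $U$. Given $G\in P_{d-1}$ and $a,b\in P_1$, consider the vector field
\[ \xi_{G,a,b}=a\,\partial_{bG}-b\,\partial_{aG}\]
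on $U\times\BP$, which has coefficients in $\CO(1)$. It sends the equation of $\CU$ to $a\cdot bG-b\cdot aG=0$, and so it restricts to a section of $(\ker d\rho)\otimes\rho^*\CO(1)$ on $\CU$. These sections generate this bundle, as in \cite{Voi96}. Indeed, if $a(p)\neq 0$ and $b(p)=0$, then the value of $\xi_{G,a,b}$ at $(F,p)$ is a nonzero multiple of $bG$, and such products span \eqref{vertical}.

By adjunction $K_\CU\otimes\rho^*\CO(n+2-d)$ has a nowhere vanishing section $\Omega$. For $Q\in P_{d-2n-2}$ and vector fields $\xi_1,\dots,\xi_n$ of the above form, the twists in
\begin{equation}\label{eta}
\eta=Q\cdot\Omega(\xi_1,\dots,\xi_n,-)
\end{equation}
add up to zero. Thus $\eta\in H^0(\CU,\Omega^r_\CU)$.

\begin{lemma}\label{forms}
\begin{enumerate}
\item For every line $\ell\subset\BP$, the forms \eqref{eta} restrict to zero on $\rho^{-1}(\ell)$.
\item Let $p_1,\dots,p_k\in X_F$ be distinct, with $1\leq k<d-2n$. Let $E\subset T_{(F,p_1)}\CU$ be a subspace of dimension $r$ with $d\rho(E)=T_{p_1}\BP$. Then there is a form \eqref{eta} which is nonzero on $E$ and vanishes at the points $(F,p_2),\dots,(F,p_k)$.
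\end{enumerate}
\end{lemma}
\begin{proof}
The variety $\rho^{-1}(\ell)$ is smooth of dimension $r$ and its tangent spaces contain $\ker d\rho$. So $\xi_1$ is linearly dependent on any basis of such a tangent space, which gives (1).

In (2) we have $E+\ker d\rho=T_{(F,p_1)}\CU$. We can therefore choose $\xi_1,\dots,\xi_n$ whose values at $(F,p_1)$ span a complement of $E$. Since $k-1\leq d-2n-2$, there is a product $Q$ of $d-2n-2$ linear forms which vanishes at $p_2,\dots,p_k$ but not at $p_1$.
\end{proof}

\subsection{Hypersurfaces in projective space}
We write $h=c_1(\CO(1))$.

\begin{theorem}\label{support}
Let $X\subset\BP^{n+1}$ be a very general hypersurface of degree $d\geq 2n+2$, with $n\geq 1$. Let $p_1,\dots,p_k\in X$ be distinct points, $k\geq 1$, and let $m_1,\dots,m_k$ be nonzero integers such that
\[ m_1[p_1]+\dots+m_k[p_k]\in\BQ\cdot h^n\subset\CH_0(X)_\BQ.\]
Then $k\geq d-2n$.
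\end{theorem}
\begin{proof}
There are only countably many choices of $k<d-2n$ and $m_1,\dots,m_k$, so we may fix one of them. Put $m=\sum m_i$. Comparing degrees, the relation reads
\begin{equation}\label{rel}
d\sum_i m_i[p_i]=m\,h^n\in\CH_0(X_F)_\BQ.
\end{equation}
The tuples $(F,p_1,\dots,p_k)$ with distinct $p_i\in X_F$ form a smooth variety over $U$. By Lemma \ref{countable}, those satisfying \eqref{rel} form a countable union of closed subvarieties. We have to show that none of these dominates $U$. Suppose that one does, and let $\Sigma$ be its smooth locus.

The action $g\cdot(F,p_i)=(F\circ g^{-1},gp_i)$ of $\GL_{n+2}$ preserves \eqref{rel}. So the smooth variety $T=\GL_{n+2}\times\Sigma$ also parametrizes tuples satisfying \eqref{rel}. The map $p_1\colon T\to\BP$ is a submersion because $\BP$ is homogeneous, and the dominant map $F\colon T\to U$ is a submersion at a general point $s\in T$. Since $r\geq n+1$, a general $r$-dimensional subspace of $T_sT$ maps isomorphically to the tangent space of $U$ and onto the tangent space of $\BP$. Let $S\subset T$ be a smooth locally closed subvariety through $s$ with such a tangent space. After shrinking $S$ around $s$, the map $S\to U$ is \'etale and $p_1\colon S\to\BP$ is a submersion.

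The family $\CY=S\times_U\CU\to S$ has sections $\sigma_1,\dots,\sigma_k$ given by the points $p_i$. Choose a line $\ell\subset\BP$ which is transversal to $\CY_s$. After replacing $S$ by a connected \'etale neighborhood of $s$, the preimage of $\ell$ in $\CY$ is the disjoint union of $d$ sections $\lambda_1,\dots,\lambda_d$. Their sum represents $h^n$ on every fiber. We pull the forms \eqref{eta} back along the \'etale map $\CY\to\CU$. By \eqref{rel}, Lemma \ref{mumford} and Lemma \ref{forms}(1), each of them satisfies
\[ d\sum_i m_i\,\sigma_i^*\eta=m\sum_j\lambda_j^*\eta=0.\]
Now apply Lemma \ref{forms}(2) with $E=d\sigma_1(T_sS)$. It gives a form $\eta$ such that $\sigma_1^*\eta$ is nonzero at $s$, while $\sigma_i^*\eta$ vanishes at $s$ for all $i\geq 2$. This contradicts $m_1\neq 0$.
\end{proof}

\subsection{Hypersurfaces in other varieties}
From now on $Y$ is a smooth projective variety of dimension $n+1\geq 3$ and $A$ is a very ample divisor on $Y$. We still assume $d\geq 2n+2$.

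\begin{proposition}\label{general}
Let $X\in|dA|$ be very general and let $L$ be any line bundle on $X$. If
\begin{equation}\label{relL}
c_1(L)^n=m_1[p_1]+\dots+m_k[p_k]\in\CH_0(X)_\BQ
\end{equation}
with $k\geq 1$, positive integers $m_i$ and not necessarily distinct points $p_i$, then $k\geq d-2n$.
\end{proposition}
\begin{proof}
By Lemma \ref{pic} we may replace $L$ by a power, and so it is enough to consider restrictions of line bundles on $Y$.

We first find one smooth member $X_1\in|dA|$ on which the statement holds for all such restrictions. A general linear projection gives a finite morphism $f\colon Y\to\BP^{n+1}$ with $f^*\CO(1)=\CO(A)$. Let $X'\subset\BP^{n+1}$ be a very general hypersurface of degree $d$. Then $X_1=f^{-1}(X')$ is smooth by Bertini's theorem. For $L\in\Pic(Y)$ the class $f_*(c_1(L)^n)\in\CH_1(\BP^{n+1})$ is a multiple of the class of a line. By the projection formula,
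\[ f_*\big(c_1(L_{|X_1})^n\big)=f_*\big(c_1(L)^n\big)\cdot X'\in\BZ\cdot h^n\subset\CH_0(X').\]
Hence a relation \eqref{relL} on $X_1$ gives $\sum m_i[f(p_i)]\in\BQ\cdot h^n$ on $X'$. As the $m_i$ are positive, this cycle is nonzero. Its support has at most $k$ points, so $k\geq d-2n$ by Theorem \ref{support}.

Now let $N\subset|dA|$ be the open set of smooth members and $\CY\to N$ the universal family. Fix $k<d-2n$, positive integers $m_1,\dots,m_k$ and a connected component $\Pi$ of the Picard scheme of $Y$. There are countably many such choices. The variety
\[ T=\underbrace{\CY\times_N\dots\times_N\CY}_{k}\times\,\Pi\]
is smooth and proper over $N$. We apply Lemma \ref{countable} to the pullback of $\CY$ to $T$, using its $k$ tautological sections and a Poincar\'e bundle on $Y\times\Pi$. It shows that the tuples $(X,p_1,\dots,p_k,L)\in T$ satisfying \eqref{relL} form a countable union of closed subvarieties. Their images in $N$ are closed and do not contain $X_1$. So a very general $X$ lies in none of them.
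\end{proof}

\begin{theorem}\label{main}
Let $X\in|dA|$ be very general, with $n\geq 2$ and $d\geq 2n+2$. If the special fiber of a degeneration of $X$ is generically reduced and all its irreducible components are rationally connected, then it has at least $d-2n$ components. In particular $X$ has no toric degeneration.
\end{theorem}
\begin{proof}
The bound follows from Theorem \ref{obstruction} and Proposition \ref{general}. Since $d-2n\geq 2$, it excludes a toric special fiber.
\end{proof}

\section{Relation to finite generation}\label{relation}

Throughout this section $X$ is as in Theorem \ref{main}.

\subsection{Khovanskii bases and prime cones}
We consider surjective valuations $\nu\colon\CC(X)^*\to\BZ^n$ which are trivial on $\CC$, where $\BZ^n$ carries any total group order. This includes the valuations given by admissible flags on all birational models of $X$.

Let $I\subset\CC[z_1,\dots,z_a]$ be a prime ideal, homogeneous for some positive degrees of the $z_i$ and containing none of them, such that $X\cong\Proj\CC[z]/I$. The tropical variety $\Trop(I)$ consists of the weights $w$ for which $\ini_w(I)$ contains no monomial. It is a subfan of dimension $n+1$ of the Gr\"obner fan. Following \cite{KM19}, a cone of $\Trop(I)$ is called \emph{prime} if $\ini_w(I)$ is a prime ideal for $w$ in its relative interior.

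\begin{corollary}\label{khov}
\begin{enumerate}
\item For every ample $L$ and every $\nu$ as above, the semigroup $\Gamma(L,\nu)$ of \eqref{semigroup} is not finitely generated.
\item For every $I$ as above, $\Trop(I)$ has no prime cone of dimension $n+1$.
\item For every embedding $X\subset\BP^M$, the closure of the $\GL_{M+1}$-orbit of $X$ in the Hilbert scheme contains no toric variety.
\end{enumerate}
\end{corollary}
\begin{proof}
In each case we show that otherwise $X$ has a toric degeneration.

For (1) this is Anderson's theorem \cite{And13}. We recall the argument, which works for any order on $\BZ^n$. Use $s_0$ to view $R_m=H^0(X,L^m)$ as a subspace of $\CC(X)$, and write $\Gamma=\Gamma(L,\nu)$. The residue field of $\nu$ is $\CC$ by Abhyankar's inequality, so $\dim R_m$ is the number of elements of $\Gamma$ of degree $m$. A homomorphic section of $\nu$ assigns to every nonzero rational function a leading coefficient in $\CC^*$, in a multiplicative way. Suppose $\Gamma$ is generated by the degrees and values of homogeneous elements $f_1,\dots,f_a$ of $R=\bigoplus R_m$, which we normalize to have leading coefficient $1$. Then $z_i\mapsto f_i$ gives a presentation $R=\CC[z]/I$. Likewise $\CC[\Gamma]=\CC[z]/J$, with $J$ generated by finitely many binomials $z^\alpha-z^\beta$. For each of these, $f^\alpha-f^\beta$ is a linear combination of monomials in the $f_i$ of the same degree and of strictly larger value. A finite set of positive elements of $\BZ^n$ does not contain $0$ in its convex hull, so some linear map $l\colon\BZ^n\to\BZ$ preserves these finitely many strict inequalities. For $w_i=l(\nu(f_i))$ we get $J\subset\ini_w(I)$, and equality holds because the Hilbert functions agree. Thus $X$ degenerates to the toric variety $\Proj\CC[\Gamma]$.

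For (2), let $w$ be an integral point in the relative interior of a prime cone of dimension $n+1$. The ideal $\ini_w(I)$ is homogeneous for all weights in the linear span of the cone, so its zero set is stable under a subtorus of $(\CC^*)^a$ of dimension $n+1$. This zero set is irreducible of dimension $n+1$ and meets $(\CC^*)^a$. It is therefore an orbit closure, and $\Proj\CC[z]/\ini_w(I)$ is a toric variety.

For (3), any point in the closure of the orbit is the image of $0$ under a morphism from a smooth pointed curve $(B,0)$ which maps $B\setminus\{0\}$ into the orbit. The pullback of the universal family is a degeneration of $X$.
\end{proof}

Embedding $X$ in a projective toric variety other than a projective space does not help, since the flat limit of $X$ under a one-parameter subgroup is again the special fiber of a degeneration. By (3), neither does a sequence of Gr\"obner degenerations with changes of coordinates in between.

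\subsection{Mori dream spaces}
Proposition \ref{specialize} also applies when the special fiber is not rationally connected, as long as its center is a point.

\begin{corollary}\label{dream}
Let $L$ be an ample line bundle on $X$ and let $E$ be a prime divisor on a smooth birational model of $X$ whose center on $X$ is a closed point $p$. Then the algebra
\[ \CR=\bigoplus_{m\geq 0,\ j\in\BZ}\{s\in H^0(X,L^m)\ |\ \ord_E(s)\geq j\}\,t^{-j}\]
is not finitely generated. In particular there is no point of $X$ whose blow-up is a Mori dream space.
\end{corollary}
\begin{proof}
Suppose that $\CR$ is finitely generated, and grade it by $m$. It is a torsion-free $\CC[t]$-algebra, and $\CX=\Proj\CR\to\BA^1$ is a trivialized degeneration of $X$. The ring $\CR/t\CR$ is the associated graded ring of a valuation, so the special fiber $V$ is integral. Let $s,s'\in H^0(X,L^m)$ be nonzero, of orders $j,j'$ along $E$. Then $st^{-j}$ and $s't^{-j'}$ lie in $\CR\setminus t\CR$, so their ratio is a unit at the generic point of $V$. Hence $\ord_V(s/s')=j-j'$, that is, $\ord_V$ restricts to $\ord_E$ on $\CC(X)$. It follows that the center of $V$ is $p$. Proposition \ref{specialize} now gives a relation \eqref{relL} with $k=1$, contradicting Proposition \ref{general}.

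If $E$ is the exceptional divisor of the blow-up of $p$, then $\CR$ is the ring of sections of the divisors $mL-jE$. On a Mori dream space this ring would be finitely generated \cite{HuK00}.
\end{proof}

\subsection{Questions}
The proof of Theorem \ref{support} differentiates with respect to the coefficients of $X$, and gives no example over $\overline\BQ$. In fact the Bloch--Beilinson conjectures predict that all $\overline\BQ$-points of a smooth hypersurface of dimension at least $2$ in $\BP^{n+1}_{\overline\BQ}$ are rationally equivalent, in which case our obstruction vanishes.

\begin{question}
Does every smooth projective variety over $\overline\BQ$ have a toric degeneration?
\end{question}

The obstruction also vanishes whenever $\CH_0(X)=\BZ$.

\begin{question}
Does every smooth projective rationally connected variety have a toric degeneration?
\end{question}

\section{Constructions and examples}\label{examples}

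\subsection{Degenerations from lines}
We now show that Theorem \ref{main} is sharp for $Y=\BP^{n+1}$. The degenerations come from lines which meet $X$ in few points. The existence of such lines is classical, compare \cite{IL23}.

\begin{lemma}\label{line}
Let $X\subset\BP^{n+1}$ be a general hypersurface of degree $d\geq 2$ and put $e=\min(d,2n+1)$. Then there is a line $\ell\not\subset X$ which meets $X$ with multiplicity at least $e$ at some point.
\end{lemma}
\begin{proof}
We use affine coordinates $x,y_1,\dots,y_n$. For a polynomial $f$ of degree at most $d$, define $\Phi_f\colon\CC^n\times\CC^n\times\CC\to\CC[x]/(x^e)$ by
\[ \Phi_f(a,b,c)=f\big(x+c,\ a+b(x+c)\big).\]
A zero of $\Phi_f$ is a line $y=a+bx$ together with a point of contact of order at least $e$. For
\[ f_0=x^e+\sum_{1\leq i\leq e/2}y_i\,x^{2i-2}\]
the origin is a zero. The partial derivatives of $\Phi_{f_0}$ there include $x^{2i-2}$ and $x^{2i-1}$ for $1\leq i\leq e/2$, as well as $ex^{e-1}$. So $\Phi_{f_0}$ is a submersion at the origin, and for every $f$ close to $f_0$ the map $\Phi_f$ has a zero close to the origin. The corresponding line is not contained in $\{f=0\}$, because $f_0(x,0)\neq 0$. The polynomials with the required property thus form a constructible set with nonempty interior in the Euclidean topology, and such a set contains a dense Zariski open set.
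\end{proof}

\begin{proposition}\label{construct}
Let $X\subset\BP^{n+1}$ be a smooth hypersurface of degree $d\geq 2$, and let $\ell\not\subset X$ be a line meeting $X$ in exactly $k$ distinct points. Then $X$ has a degeneration whose special fiber is a reduced union of $k$ rational varieties. If $k=1$, then $X$ has a toric degeneration.
\end{proposition}
\begin{proof}
Choose coordinates such that $\ell=\{x_2=\dots=x_{n+1}=0\}$ and let $F$ be the equation of $X$. Let $p_1,\dots,p_k$ be the points of $X\cap\ell$, let $m_1,\dots,m_k$ be their multiplicities and let $q$ be a common multiple of the $m_i$. The hypersurface
\[ \CX'=\{F(x_0,x_1,t^qx_2,\dots,t^qx_{n+1})=0\}\subset\BP^{n+1}\times\BA^1\]
is a degeneration of $X$ with special fiber $\sum m_iH_i$, where $H_i$ is the hyperplane spanned by $p_i$ and $\{x_0=x_1=0\}$. Its normalization $\CX$ is again a degeneration of $X$, and every component of $\CX_0$ is finite over one of the $H_i$. By \cite[Example 1.2.3]{Ful98},
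\begin{equation}\label{ef}
m_i=\sum_{V\to H_i}\ord_V(t)\,[\CC(V):\CC(H_i)],
\end{equation}
where $V$ runs through the components of $\CX_0$ over $H_i$. We claim that there is only one such $V$, that $\ord_V(t)=1$, and that $V$ is rational.

This is clear from \eqref{ef} if $m_i=1$. If $m_i\geq 2$, change the coordinates $x_0,x_1$ so that $p_i=[1:0:\dots:0]$. On the chart $x_0=1$ we have $F=x_1^{m_i}u(x_1)+\sum_{j\geq 2}x_jG_j$ with $u(0)\neq 0$, and the linear form $\lambda=\sum_{j\geq 2}G_j(0)x_j$ is nonzero because $X$ is smooth at $p_i$. On $\CX'$ we get
\[ \left(\frac{x_1}{t^{q/m_i}}\right)^{m_i}=-\frac{1}{u(x_1)}\sum_{j\geq 2}x_j\,G_j(x_1,t^qx_2,\dots,t^qx_{n+1}).\]
The right hand side is a unit at the generic point of $H_i=\{t=x_1=0\}$, with residue $-\lambda/u(0)$. So every $\CC(V)$ contains an $m_i$-th root of $\lambda$, which has degree $m_i$ over $\CC(H_i)=\CC(x_2,\dots,x_{n+1})$ by Eisenstein's criterion. By \eqref{ef} there is a single $V$, it has $\ord_V(t)=1$, and $\CC(V)=\CC(x_2,\dots,x_{n+1})(\lambda^{1/m_i})$. This field is purely transcendental, which proves the claim.

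Thus $\CX_0$ is generically reduced with $k$ rational components. As a Cartier divisor on a normal variety it has no embedded points, so it is reduced.

For $k=1$ we use the degeneration of \cite{IL23}. We may assume that $F_{|\ell}=x_1^d$ and $\lambda=x_2$. For the weights $w=(0,1,d,\dots,d)$ we then have
\[ \ini_w(F)=x_1^d+x_0^{d-1}x_2.\]
This binomial is irreducible, so it defines a toric variety.
\end{proof}

\begin{theorem}\label{sharp}
Let $X\subset\BP^{n+1}$ be a very general hypersurface of degree $d$, with $n\geq 2$. Then $X$ has a toric degeneration if and only if $d\leq 2n+1$. Among the degenerations of $X$ whose special fiber is a reduced union of rational varieties, the least number of components is $\max(1,d-2n)$.
\end{theorem}
\begin{proof}
The case $d=1$ is trivial. For $d\geq 2$ the line of Lemma \ref{line} meets $X$ in at most $\max(1,d-2n)$ points, so Proposition \ref{construct} gives the existence statements. For $d\geq 2n+2$, Theorem \ref{main} gives the lower bound and excludes a toric degeneration.
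\end{proof}

\subsection{Surfaces in $\BP^3$}
By Theorem \ref{sharp} a very general quintic surface has a toric degeneration, while a very general sextic can be broken into two rational surfaces but does not degenerate to a single one. One can say exactly how far from rational the irreducible degenerations are.

\begin{corollary}
Let $X\subset\BP^3$ be a very general surface of degree $d\geq 6$, and let $V$ be the special fiber of a degeneration of $X$. If $V$ is integral and not birational to $X$, then it is birationally ruled over a curve of genus at least $\binom{d-1}{2}-3$. This bound is attained.
\end{corollary}
\begin{proof}
We may assume that the degeneration is trivialized. Let $Z\subset X$ be the center of $V$. It is not a point, by Propositions \ref{specialize} and \ref{general}. If $Z=X$, then the discrete valuation ring $\CO_{\CX,V}$ dominates the local ring of $X\times B$ along $X\times\{0\}$. The two rings are then equal and $V$ is birational to $X$. So $Z$ is a curve.

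In this case $V$ is an exceptional divisor over the smooth variety $X\times B$. By Abhyankar's theorem \cite[Theorem VI.1.2]{Kol96} it is birational to $D\times\BP^1$ for a smooth projective curve $D$. Xu \cite{Xu94} proved that every curve on $X$ has geometric genus at least $\binom{d-1}{2}-3$, and that this genus is attained by tritangent plane sections. In particular $Z$ is not rational. Hence the map $V\dashrightarrow Z$ factors through $D$, and the bound follows. Conversely, if $X=\{F=0\}$, then the family $F(tx_0,x_1,x_2,x_3)=0$ degenerates $X$ to the cone over the plane section $x_0=0$. This section is integral because $\Pic(X)$ is generated by $\CO(1)$, and we choose the plane to be tritangent.
\end{proof}

\subsection{Products}
The examples of Theorem \ref{main} are of general type, but this is not essential. Let $X\subset\BP^{n+1}$ be very general of degree $d\geq 2n+2$, with $n\geq 2$, and let $W$ be any smooth projective variety, of dimension $e$. Since $H^1(X,\CO_X)=0$, every ample line bundle on $X\times W$ has the form $L=L_1\boxtimes L_2$ with $L_1$ and $L_2$ ample. The pushforward of $c_1(L)^{n+e}$ to $X$ is
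\[ \binom{n+e}{n}\deg\big(c_1(L_2)^e\big)\,c_1(L_1)^n.\]
By Proposition \ref{general} this is not a multiple of the class of a point. Theorem \ref{obstruction} then shows that $X\times W$ has no toric degeneration. Taking $W=\BP^e$ gives uniruled examples in every dimension at least $3$.

\end{document}
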